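# Bareket's conjecture for convex domains

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a bounded Lipschitz domain Ω ⊂ ℝⁿ and α > 0, let
$$\lambda_1(\Omega,\alpha)=\inf_{0\ne u\in H^1(\Omega)}\frac{\int_\Omega|\nabla u|^2-\alpha\int_{\partial\Omega}u^2}{\int_\Omega u^2}.$$
This is the first Robin eigenvalue with negative boundary parameter −α. Bareket [2] conjectured in 1977 that the disk maximizes it at fixed area. Freitas and Krejčiřík [8] showed that spherical shells beat the ball for large α. For convex domains the conjecture has remained open in every dimension n ≥ 2; see [1, 3, 10].

Normalize the volume to that of the unit ball B₁. The best previous results are the following.

* The ball is a local maximizer for every α (Ferone, Nitsch and Trombetti [7]).
* In every dimension it is the maximizer among convex domains when α is sufficiently small (Gavitone, Krejčiřík and Paoli [9]).
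* In the plane it is the unique maximizer among all Lipschitz domains for α < α_c ≈ 4.1115, and an annulus beats it for α > α_c (Dai, Sun and Zhang [6], extending [8]).
* At fixed *perimeter* the ball is always the maximizer ([1] in the plane, [3] for convex domains, Zhao [12] in general). For a given domain, this inequality is weaker than the one at fixed volume.

We settle the convex case.

**Theorem.** *Let n ≥ 2 and α > 0. Let Ω ⊂ ℝⁿ be a bounded convex domain and Ω\* a ball of the same volume. Then λ₁(Ω,α) ≤ λ₁(Ω\*,α), with equality only if Ω is a ball.*

With the above normalization, we prove this for n ≥ 3 and every α, and for n = 2 and α ≥ 4.1. The remaining planar range is contained in the theorem of [6] quoted above, and we do not reprove it. Our arguments are not computer-assisted. They do not cover nonconvex simply connected planar domains.

**Method.** We take our initial reformulation from Bundrock's study of exterior domains [4]: we freeze the eigenvalue and treat the Robin parameter as a Steklov eigenvalue. That study also reduces shape comparison to inequalities for the Hadamard density of the ball, which is built from a quotient of modified Bessel functions. Our function L is the interior counterpart of that density.

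The comparison in [4] is local, whereas our construction is global. We use parallel coordinates, as in [8], but measure distance from an auxiliary convex body rather than from ∂Ω. This body solves a transport problem modelled on moment measures [5]. The Blaschke–Santaló inequality on its parallel sets then reduces the theorem to a one-dimensional inequality.

We use three classical facts about a convex body K; see [11]. Here h_K is the support function and K° is the polar body.

* **(C1)** If the centroid of K is 0, then |K||K°| ≤ |B₁|².
* **(C2)** If the centroid of K is 0, then h_K(ν) is at least 1/(n+1) times the width of K in direction ν.
* **(C3)** The quantity $|\partial K|^{1/(n-1)}$ is monotone and superadditive under Minkowski addition.

## 2. The radial function

Let S be the unit sphere, and put
$$m=n-1,\quad \beta=\frac n{n+1},\quad \gamma=\frac1{n+1},\quad \varepsilon=\frac m{n+1},\quad p=n\varepsilon=m\beta .$$
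By scaling, assume |Ω| = |B₁|. Assume that Ω is not a ball, so that |∂Ω| > |S|. Write λ₁(B₁,α) = −k². It suffices to find u with
$$Q(u):=\int_\Omega(|\nabla u|^2+k^2u^2)-\alpha\int_{\partial\Omega}u^2<0 .$$

Let U be the radial eigenfunction of B₁, so that U″ + mU′/s = k²U, U(1) = 1 and U′(1) = α. Extend U to a function F on ℝ by F = U(0) for s ≤ 0 and $F=e^{\alpha(s-1)}$ for s ≥ 1. Set q = F′² + k²F². On [0,1] put
$$\rho=U'/U,\qquad L=U^2\rho',\qquad \Pi=k^2U^2-U'^2,\qquad L_0=L(0),\qquad \Lambda=L(1).$$
The equation for U gives k² = α² + mα + Λ and
$$\Pi'=\frac{2mU'^2}{s},\quad sL'+mL=\frac{mUU'}s,\quad \Pi=nL+sL',\quad q=2U'^2+\Pi,\quad (UU')'=2U'^2+L. \tag{1}$$
Since U is a power series in s² with positive coefficients, so are Π, L and q. In particular, L is increasing and convex in s². Also Π(0) = q(0) = nL₀, and
$$\Pi-nL_0\ge(n+2)(L-L_0).\tag{2}$$

Put z = sρ, Y = s²ρ′, J = sL′/L and X = 2z − J = −sρ″/ρ′. By (1), Y = mz/(m+J).

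**Lemma 1.** *We have 0 ≤ X ≤ 3J/m. If n ≥ 3, then X ≤ 2. If n = 2, then Y ≤ 4/5.*

*Proof.* All four functions vanish at 0. With a dot denoting s d/ds,
$$\dot z=z+Y,\qquad \dot Y=(2-X)Y,\qquad \dot J=(m+J)X-J .$$
Wherever X < 0 we have $\dot X=2\dot z-\dot J>0$, so X ≥ 0. From $2\dot z\le 2(J+X)$ and $\dot J\ge mX-J$ we get $\dot X-3\dot J/m\le -n(X-3J/m)$, so X ≤ 3J/m.

If m ≥ 2, the expression
$$\dot X=\frac{(J+X)(2m+J)}{m+J}-(m+J)X+J$$
decreases in X. At X = 2 it equals (2−m)(2m+J)/(m+J) ≤ 0. Hence X ≤ 2.

If m = 1, the first assertion gives z/(1+2z) ≤ Y ≤ 2z/(2+z). So Y ≥ 4/5 forces z ≥ 4/3 and X = 2z + 1 − z/Y ≥ 2, whence $\dot Y\le0$. ∎

For 0 < s < 1 write
$$\tau=1-s,\qquad \mu=\frac{\alpha-\rho(s)}{\tau\rho'(s)},\qquad c_s=\frac{1+2s}{3(1+s)} .$$
Then
$$\mu\ge s\ \ (n\ge3),\qquad \mu\ge\tfrac25 s\ \ (n=2),\qquad \mu\ge\Big(1+c_s\frac{\Lambda-L}{L}\Big)^{-3/m}.\tag{3}$$
The first bound holds because Y is nondecreasing. For the second, on [s,1] we have Y ≥ z(s)/(1+2z(s)) ≥ 2Y(s)/5. For the third, note that $\rho'L^{3/m}$ is nondecreasing. Convexity in s² bounds the mean of L on [s,1] by L(s) + c_s(Λ − L(s)), and Jensen's inequality finishes the proof. In particular,
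$$L(1-\mu)\le 3c_s(\Lambda-L)/m.\tag{4}$$

Finally, let t ≥ 0, r = y + t and R = s + t. By (1), the y-derivative of (UU′ + tL)rᵐ is qrᵐ + t²L′rⁿ⁻². Therefore
$$\alpha U(s)^2R^m-\int_0^s q\,r^m\,dy=R^mL(s)(\tau\mu-t)+L_0t^n+t^2\int_0^s r^{n-2}\,dL.\tag{5}$$

## 3. The case n ≥ 3 and Λ ≤ nL₀

Here and in Section 6 we use, for 0 < s < 1, the notation
$$R=s^{-2/m},\quad \delta=R-1,\quad t=R-s,\quad \xi=s/R,\quad T=t^2/R,\quad H=m\delta-2\tau .$$
The Taylor coefficients of mδ in τ are positive and nonincreasing. Hence
$$0\le sH\le(1+2/m)\tau^2,\qquad mt=(m+2)\tau+H.\tag{6}$$
For every x we have the identity
$$1-s^2-mx\delta-3c_s\tau(1-x)=\frac{\tau(s^2-x)}{1+s}-xH.\tag{7}$$

Suppose Λ ≤ nL₀. Choose s so that |∂Ω| = |S|Rᵐ, and take u = F(s − dist(·,∂Ω)). By (C3), the inner parallel set at distance s − y has perimeter at most |S|(y+t)ᵐ. Writing q = nL₀ + (q − nL₀) and using (5), we obtain
$$-\frac{Q(u)}{|\partial\Omega|}\ge L_0(1-s^2)-\delta(L-L_0)-\tau L(1-\mu)+T\int_0^s(r/R)^{n-2}dL .$$

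Put x = (L(s) − L₀)/(Λ − L₀), which lies in (0,s²]. Since $r/R\ge(y/s)^\xi$ and L is convex in y², the last integral is at least 2(L − L₀)/(2 + (n−2)ξ). Also L₀ ≥ (Λ − L₀)/m. By (4) and (7),
$$-\frac{m\,Q(u)}{(\Lambda-L_0)|\partial\Omega|}\ge x\Big(\frac{2mt^2}{2t+ns}-H\Big).$$
This is positive, since (6) gives 2t(mt − H) = 2(m+2)tτ > nsH. The theorem follows in this case.

## 4. Reduction to one dimension

From now on, assume that either n ≥ 3 and Λ > nL₀, or n = 2 and α ≥ 4.1. Section 8 shows that Λ > nL₀ in the second case too.

Let λ = β if n ≥ 3, and λ = 3/5 if n = 2. On [0,1] define
$$B=\min\{\Lambda,\ nL_0+\lambda(\Pi-nL_0)\},$$
and extend B by constants to ℝ. It reaches Λ at a point $s_*\in(0,1)$. By (2),
$$B\ge\min(\Lambda,nL)\quad\text{on }[0,1].\tag{8}$$
Put
$$\omega=q-B\ge0,\qquad \ell=\frac{sB'}p,\qquad A=s^\varepsilon\ell,\qquad M_*=\frac\Lambda n+\Big(\frac1p-\frac1n\Big)\int s^n\,dB,\qquad c=\frac1{n(n+1)} .$$
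The functions ℓ and A vanish outside $(0,s_*)$. On that interval,
$$\ell=(2\lambda/\beta)U'^2\le 2U'^2,\qquad \omega=2U'^2+(1-\lambda)(\Pi-nL_0).$$

For s ∈ ℝ and N ≥ 0, let $\varphi(y)=(1-N^{1/m}(s-y))_+^m$ and define
$$E(s,N)=\alpha F(s)^2-M_*N-\int_{-\infty}^s\Big[\big(\omega(y)-c(\Lambda-B(s))\big)\varphi-A(y)N^\gamma\varphi^\beta\Big]_+dy .$$
The integrand vanishes for y ≤ 0. Since $\int_0^1qy^m\,dy=\alpha$, integration by parts gives E(1,1) = 0.

**Proposition 2.** *For every s > 0 with s ≠ 1 there is N_s > 0 such that E(s,N_s) > 0. These numbers can be chosen so that N_s > 1 for s > 1 and N_s → 1 as s → 1.*

We prove this in Sections 5–8. First we show that it implies the theorem.

**Step 1: a continuous choice of N.** The expression [⋯]₊ is jointly convex in (φ,N). It is nonnegative and vanishes at φ = 0, so it is nondecreasing in φ. Since φ is convex in N, the function E is concave in N. It is also continuous, and E(s,0) > 0 for s ≤ 0.

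A partition of unity on ℝ∖{1} therefore gives a continuous function N: ℝ → [0,∞) with the following properties:

* N = 0 on (−∞,0], N(1) = 1, and N ≥ 1 on [1,∞);
* E(s,N(s)) > 0 for s ≠ 1.

**Step 2: the trial function.** Let $\mathcal N(s)=\int_0^sN$. For ψ ∈ C(S), put $g_\psi(x)=\max_{\theta\in S}(x\cdot\theta-\psi(\theta))$. We minimize
$$\int_{\partial\Omega}\mathcal N(g_\psi)\,dS+\int_S\psi\,d\theta .$$
Replacing ψ by $\max_{x\in\partial\Omega}(x\cdot\theta-g_\psi(x))$ does not increase ψ and leaves $g_\psi$ unchanged on ∂Ω. So a minimizing sequence may be taken uniformly Lipschitz. It is bounded, because N ≥ 1 on [1,∞) and |∂Ω| > |S|. Hence a minimizer ψ exists. Write $g=g_\psi$.

Vary ψ first by constants and then by nonnegative continuous functions. This gives
$$\int_{\partial\Omega}N(g)\,dS=|S|,\qquad (\nabla g)_\#\big(N(g)\,dS\big)\le d\theta.\tag{9}$$
In the second statement, dS is restricted to the points of ∂Ω at which g is differentiable. At those points ∇g is the unique maximizing θ.

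Our trial function is u = F(g). It satisfies |∇u|² + k²u² = q(g) almost everywhere.

**Step 3: normal segments.** Fix $\bar s>1+\max_{\overline\Omega}g$. The convex hypersurface $\Sigma=\partial(\{g\le\bar s-1\}+B_1)$ is C^{1,1}, and $g=\bar s-\operatorname{dist}(\cdot,\Sigma)$ near $\overline\Omega$. For w ∈ Σ, let θ(w) be the outer normal, let κᵢ be the principal curvatures, and let G = ∏κᵢ.

Up to the cut locus, the map $(w,s)\mapsto w-(\bar s-s)\theta(w)$ is injective, and g = s at the image point. It covers Ω up to a null set. Its Jacobian is $f(w,s)=\prod_i(1-(\bar s-s)\kappa_i)$. The arithmetic–geometric mean inequality gives
$$\partial_sf^{1/m}\ge G^{1/m}.$$

Consider those w whose segment meets Ω. All dw-integrals below are over this set. The segment lies in Ω for s in an interval (s₋,s₊). It leaves Ω at a point x(w) ∈ ∂Ω, where g = s₊ and ∇g = θ(w).

A line meeting an open convex set leaves it transversally, so x(w) is locally Lipschitz. It is also injective. By the area formula, on the set of exit points,
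$$dS=j\,dw,\qquad j=\frac{f(w,s_+)}{\theta\cdot\nu},$$
where ν is the outer normal of Ω. By (9) and the area formula for θ, we have N(s₊)j ≤ G almost everywhere. Consequently, with N = N(s₊),
$$G\ge Nj,\qquad f(w,y)\le j\,\big(1-N^{1/m}(s_+-y)\big)_+^m\quad\text{for } s_-<y<s_+.\tag{10}$$

**Step 4: an affine isoperimetric inequality.** Let V(s) be the volume of the convex set Ω_s = Ω ∩ {g < s}. Let V₀(s) be the part of this volume carried by segments with s₊ < s. Suppose V(s) > 0. Put the origin at the centroid of Ω_s, and let h be its support function.

The exit points with s₊ < s lie on ∂Ω_s. At such a point, (C2) gives h(ν) ≥ (s₊ − s₋)(θ·ν)/(n+1). Since f increases in s, these points contribute at least V₀/(n+1) to $nV=\int_{\partial\Omega_s}h\,dS$. Together with (C1), this gives
$$\int_{s_-<s<s_+}h(\theta)f\,dw\le n(V-cV_0),\qquad \int_{s_-<s<s_+}h(\theta)^{-n}G\,dw\le\int_Sh^{-n}\le\frac{|S|^2}{nV}.$$
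Apply Hölder's inequality, as in the classical proof of the affine isoperimetric inequality, and then Young's inequality:
$$\int_{s_-<s<s_+}G^\gamma f^\beta dw\le|S|^{1-\varepsilon}\big(n(V-cV_0)\big)^\varepsilon\le(1-\varepsilon)|S|s^p+p\,s^{p-n}(V-cV_0).$$
This holds for all s > 0, trivially so if V(s) = 0.

Multiply by $s^{n-p}dB/p=A\,ds$ and integrate. Since $\int V\,dB=\int_\Omega(\Lambda-B(g))$ and |Ω| = |S|/n, we obtain
$$\int dw\int_{s_-}^{s_+}\Big\{\big(B(y)+c(\Lambda-B(s_+))\big)f+A\,G^\gamma f^\beta\Big\}dy\le|S|M_* .\tag{11}$$

**Step 5: conclusion.** Subtract the left side of (11) from $\int_\Omega q(g)=\iint qf$. The resulting integrand is nonincreasing in G, convex in f, and zero at f = 0. By (10), it is at most j times the integrand in the definition of E(s₊,N(s₊)). Using $|S|=\int_{\partial\Omega}N(g)\,dS$, we conclude that
$$Q(u)\le-\int_{\partial\Omega}E\big(g,N(g)\big)\,dS\le0 .$$
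If Q(u) = 0, then g = 1 on ∂Ω. Then (9) gives |∂Ω| = |S|, a contradiction. So Proposition 2 implies the theorem.

### A formula for s ≥ s\*

For $s\ge s_*$, put D(s,R) = RᵐE(s,R⁻ᵐ). With r = (y + R − s)₊,
$$D(s,R)=\alpha F(s)^2R^m-M_*-\int_0^s[\omega r^m-Ar^p]_+\,dy .\tag{12}$$
Define
$$K(\xi)=\frac{1-(n/p)\xi^{2\beta}+(2/m)\xi^n}{(1-\xi)^2}-1 .$$
The numerator vanishes to second order at ξ = 1, and its second derivative $2n(\xi^{n-2}-\gamma\xi^{-2\gamma})$ is increasing. By Taylor's formula, K increases from K(0) = 0 to K(1) = nβ − 1.

If s ≤ 1 and t = R − s ≥ 0, the bracket in (12) is nonnegative. Then (5) and integration by parts give
$$D=R^mL(\tau\mu-t)+\frac{\Lambda(R^n-1)}n+t^2\int_0^sr^{n-2}dL-\frac{t^2}n\int_0^sr^{n-2}\big(1+K(y/r)\big)\,dB.\tag{13}$$
In particular,
$$D(1,1+t)=O(t^2)\quad\text{as }t\downarrow0.\tag{14}$$

Auxiliary symbols in Sections 5–8 are local to each section or subsection.

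## 5. Proposition 2 for 0 < s ≤ s\*

Put
$$b=B(s)-nL_0,\qquad v=\Lambda/b\ge1,\qquad \kappa=\frac{1-\lambda}\lambda,\qquad \vartheta=\big(1-c(v-1)/\kappa\big)_+ .$$
Let ω₁ = (1−λ)(Π − nL₀), which is at most κb on [0,s]. For N ≤ 1 we have (y/s)ᵐ ≤ φ ≤ 1 and $AN^\gamma\varphi^\beta\le2U'^2\varphi$. By (1), therefore,
$$E\ge\Phi+N^\gamma\int_0^sA\,(y/s)^p\,dy-M_*N,$$
where
$$\Phi=L(s)\tau\mu+\int_0^s\Big\{L-\big(\omega_1-c(\Lambda-B(s))\big)_+\Big\}dy .$$

Since c(Λ − B(s)) + L₀ ≥ cb(v−1), the last integrand is at least ϑ(L − L₀ − ω₁). By (1) and (1−λ)m ≤ 1, its integral is at least −ϑ(1−λ)s(L(s) − L₀). By (3), μ ≥ (1−λ)s. Using τ − ϑ ≥ −ϑs and (2), we get
$$\Phi\ge-\frac{\vartheta\kappa s^2b}{n+2}.$$

The power series of B gives
$$\int_0^sA\,(y/s)^p\,dy\ge a:=\frac{2s^{2\beta}b}{(n+2)p}.$$
Also $M_*\le\Lambda/p$. Choose $N=(\gamma ap/\Lambda)^{1/\beta}\le1$. Then
$$E\ge\frac{s^2b}{n+2}\Big\{\frac2m\Big(\frac{2\gamma}{(n+2)v}\Big)^{1/n}-\vartheta\kappa\Big\}.$$
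This is positive provided
$$v\vartheta^n<\frac{2}{(n+1)(n+2)}\Big(\frac2{m\kappa}\Big)^n.$$
For n ≥ 3 we have κ = 1/n. The right side exceeds $2^{n+1}e/((n+1)(n+2))>2$, while the left side is at most $ve^{-\beta(v-1)}\le4/3$. For n = 2 the right side is 3/2, while the left side is $v(5-v)_+^2/16<1.2$. ∎

## 6. Proposition 2 for n ≥ 3 and s\* ≤ s < 1

We use the notation of Section 3 and take N_s = R⁻ᵐ = s². Define s̃ by nL(s̃) = Λ. Put
$$v=\frac{nL(s)}\Lambda,\qquad x=\frac{v-1}m,\qquad d=1-\frac1R,\qquad a=\frac2m(1-s^n),\qquad \zeta=\log\frac1s .$$
Note that d < 2ζ/m. By convexity, x ≤ s². More precisely, x ≤ (s² − s̃²)/(1 − s̃²) when s ≥ s̃. Set
$$w=\min\Big\{\frac12,\frac2{3+(n-3)\xi}\Big\},$$
$$Z_0=1-s^2-mx\delta-v\tau(1-\mu),\qquad Z_1=Z_0+T(mx-K(\xi)),\qquad Z_2=Z_0+mxTw .$$
We have T = δ + τ² − s²d and T(1 + K(ξ)) = R − s² − s²a. Therefore
$$Z_1=v\tau(\mu-s)+s^2(a-vd).\tag{15}$$
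By (4) and (7),
$$Z_2\ge\frac{\tau(s^2-x)}{1+s}+x(mTw-H).\tag{16}$$

### 6.1 Reduction to Z₁ and Z₂

The last integrand in (13) increases in y. By (8), we may therefore replace dB by d min(Λ,nL), adding an atom of mass Λ(1−v) at s if v < 1. For s ≤ s̃ this gives
$$nE/\Lambda\ge Z_1.\tag{17}$$
For s > s̃ it gives $nE/\Lambda\ge Z_0+T(mx\bar w-hK(\xi))$. Here h = ((s̃+t)/R)ⁿ⁻², and $\bar w$ is the dL-mean of (r/R)ⁿ⁻² on [s̃,s].

Let i = 1/w − 1 ≥ 1. On [0,s], the function rⁿ⁻² is concave in $y^{2i}$, because (n−3)ξ + 1 ≤ 2i. Hence on [s̃,s],
$$\frac{(r/R)^{n-2}-h}{1-h}\ge\frac{y^{2i}-\tilde s^{2i}}{s^{2i}-\tilde s^{2i}}\ge\Big(\frac{y^2-\tilde s^2}{s^2-\tilde s^2}\Big)^i.$$
As L is convex in y², it follows that $\bar w\ge h+(1-h)w$. So for s > s̃,
$$nE/\Lambda\ge hZ_1+(1-h)Z_2.\tag{18}$$

### 6.2 The case n = 3

Here d = τ, ξ = s² and w = 1/2. By (3), (15) and v ≤ 1 + 2s², we have Z₁ ≥ s³τ² > 0. Moreover, $K(\xi)=(1+\xi/(1+\sqrt\xi))^2-1\ge\xi\ge x$, so Z₂ ≥ Z₁. Thus E > 0.

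For the rest of this section, n ≥ 4.

### 6.3 Bounds for mTw

We claim that
$$mTw\ge H\quad\text{if }R\le2,\qquad mTw\ge H+\tau^2\quad\text{if }s\ge\tfrac12.\tag{19}$$
The condition R ≤ 2 means $s\ge2^{-m/2}$.

Consider first the second term in the minimum defining w. On $[2^{-m/2},1]$ we have mδ ≤ τ(m+1+3s), by convexity and a check at the endpoints. Thus 0 ≤ H/τ ≤ m+2−3τ. On this range, by (6) and concavity in H/τ,
$$2mt^2-3t(H+\tau^2)=\frac{\tau^2}m\Big(m+2+\frac H\tau\Big)\Big(2m+4-3\tau-\frac H\tau\Big)\ge\frac{\tau^2}m(m+2)(2m+4-3\tau).$$
The last quantity is at least τ²n(2m+2−mτ)/m, which is at least ns(H+τ²) by (6). Hence 2mT ≥ (3+(n−3)ξ)(H+τ²).

Now consider the term 1/2. For s ≥ 1/2 we have
$$m\delta\le2\tau+\tfrac{10}3\tau^2,\qquad ms^2d\le s(1-s^2)\le2\tau-\tfrac52\tau^2.$$
With T = δ + τ² − s²d, these give mT ≥ 2(H+τ²). For $2^{-m/2}\le s\le1/2$ we have mT − 2H ≥ m(1−δ−2s) + 4τ. This lower bound is concave in s and nonnegative at both endpoints. This proves (19).

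### 6.4 The case s ≤ 1/2

We first show that Z₁ > 0. Put y = 1/v and y₀ = 16ζ/15. Since a ≥ 15/(8m), formula (15) gives
$$Z_1/v>\tau(\mu-s)-\tfrac58s^2(y_0-y)_+ .$$
If y ≥ y₀, this and μ ≥ s suffice.

Suppose y < y₀. By (3), c_s ≤ 4/9 and Bernoulli's inequality, we have μ ≥ 1/P(y), where
$$P(y)=\max\{1+4y/3,\ (5+16y)/9\}.$$
We have $P(y_0)\le e^\zeta=1/s$, as one checks from the values and slopes at ζ = log 2. Since P′ ≥ 4/3, it follows that $\mu-s\ge\frac43s^2(y_0-y)$. As τ ≥ 1/2, again Z₁ > 0.

It remains to show that Z₂ ≥ 0 when x > 0. If R ≤ 2, this follows from (16) and (19). If R > 2, then $\xi<2^{-1-m/2}$ and w = 1/2. In that case
$$K(\xi)\ge\xi\big(2-\xi-\tfrac53\xi^{3/5}\big)>1.2\,\xi>m2^{-m/2}\xi\ge ms^2/2\ge mx/2 ,$$
so Z₂ ≥ Z₁. By (17) and (18), E > 0.

### 6.5 The case s ≥ 1/2

Here 0 < ζ < 0.7. Put
$$g_0=a-d\ge\tfrac2m(1-\zeta-e^{-n\zeta})>0 .$$
By (15), Z₁ ≥ s²(g₀ − mxd). This settles the case s ≤ s̃, where x ≤ 0.

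Let s > s̃. By (16) and (19), Z₂ ≥ s²τ(1−x)/(1+s). Both lower bounds decrease in x, so we may insert x = (s² − s̃²)/(1 − s̃²). Set
$$\eta=\frac{\tilde s}s,\qquad G=\frac{(1+s)g_0}\tau,\qquad W=(1+ms^2)d-a,\qquad C=\frac{2W}{(n-2)\xi\tau^2}.$$
Then
$$hZ_1+(1-h)Z_2\ge\frac{s^2\tau^2h}{1-\tilde s^2}\Big\{\frac1h-1+\eta^2G-\frac{(1-\eta^2)W}{\tau^2}\Big\}.$$
Put b = (n−2)ξ(1−η). Then 1/h − 1 > b + b²/2, and the subtracted term equals Cb(1+η)/2. If C ≤ 2, the braces therefore exceed b²/2 − (C−1)ηb + η²G. So it suffices to prove
$$C\le2,\qquad (C-1)_+^2\le2G.\tag{20}$$

Let y = (n−2)ζ and $\chi(y)=y-1+e^{-y}$. From d ≤ 2ζ/(m+ζ) and (1+ms²)/(m+ζ) ≥ s², we obtain
$$\frac{mW}{2s^2}\le\chi(y)+\big[(\zeta-1)e^{2\zeta}+1+\zeta-\zeta^2\big].$$
The bracket divided by ζ² is increasing, by its power series, and it is negative at ζ = log 2. So we may drop it. Using also τ² ≥ sζ² and (1+s)/τ ≥ 2/ζ, we find
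$$C\le4e^{(2\zeta-1)/m}\,\frac{\chi(y)}{y^2},\qquad G\ge\frac{4(1-\zeta-e^{-2\zeta-y})}{y+\zeta}.$$
The function χ(y)/y² decreases from 1/2. The numerator in the bound for G is concave in (ζ,y), so constant lower bounds for G on a rectangle can be checked at its corners.

* If ζ ≤ 1/2, then C ≤ 2. For y ≥ 3 we have C ≤ 1, and for y ≤ 3 we have G ≥ 1/2.
* If 1/2 < ζ < 0.7, then y > 1 and C < 1.7. For y ≥ 3.3 we have C ≤ 1, and for 1 ≤ y ≤ 3.3 we have G ≥ 1/4.

This proves (20). ∎

## 7. Proposition 2 for s > 1

The following preliminaries apply in every dimension. For σ > 0, put D_σ(R) = D(R+σ,R) and x = ασ. We will find R = R(σ) ∈ (0,1), continuous in σ, such that
$$\sigma/3\le R+\sigma-1,\qquad D_\sigma(R)>0.$$
Then s = R + σ takes every value in (1,∞), and N_s = R⁻ᵐ has the required properties.

For R + σ ≥ 1, differentiating (12) gives $D_\sigma'=\Lambda\Gamma_\kappa$ with κ = mα/Λ = m + J(1), where
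$$\Gamma_\kappa(r)=\Big[e^{2\alpha(r+\sigma-1)}\Big(\kappa\frac{1-r}r-1\Big)+1\Big]r^m .$$
For n ≥ 3 we will see that α > 3/2. Put M = m + 4α and $R_\sigma=1-(1-e^{-2x})/M$. For 0 ≤ κ ≤ m + 2α and 0 ≤ w ≤ 1/M, we have
$$e^{-2\alpha w}\big(1-\kappa w/(1-w)\big)\ge1-Mw.$$
Using also (1−w)ᵐ ≥ 1 − mw, we get
$$-\int_{R_\sigma}^1\Gamma_\kappa\ge G_0\frac{\sinh^2x}{\alpha^2},\qquad G_0=\frac{2\alpha^2}M\Big(1-\frac m{3M}\Big)=\frac{4\alpha^2(m+6\alpha)}{3(m+4\alpha)^2}.\tag{21}$$

We need two more facts for n ≥ 3. Since sU″/U′ = z + Y/z ≤ 1 + z and z increases, (1) gives Π − nL₀ ≥ mU′²/(1+z). Thus on $(0,s_*)$,
$$\eta:=\frac\omega\ell-1\ge\frac\varepsilon{2(1+z)}.\tag{22}$$
Next, $L\ge\Lambda e^{-2\alpha(1-s)}$. Put b = 2α − log n, which is positive because Λ > nL₀. By (8),
$$B(s)\ge\Lambda\min\{1,(2\alpha s/b)^b\},\qquad z\le b/2\ \text{ on }[0,s_*].\tag{23}$$

### 7.1 Dimensions n ≥ 4

Lemma 1 gives
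$$\Lambda\le\frac{(n+2)\alpha}{n+2+2\alpha},\qquad \Lambda\le\frac m2,\qquad \frac{k^2}\Lambda\ge n+2\alpha.$$
We also have Λ > k²U(0)², ρ ≤ min(α, k²s/n) and k² ≤ α(n+α). Hence
$$n+2\alpha<U(0)^{-2}\le e^{2\alpha-n\alpha/(n+\alpha)}.$$
For α ≤ 3/2 the right side is at most $e^{14\alpha/11}\le4+2\alpha$, which is impossible. So α > 3/2.

Integration by parts in (12) gives D_σ(1) = −I₁ − I₂ − I₃, where
$$I_1=\int_0^1\big(F'(r+\sigma)-\rho(r)F(r+\sigma)\big)^2r^m\,dr$$
and, with r = (y−σ)₊,
$$I_2=\int\Big(\int_r^yv^{p-1}(y^{2\beta}-v^{2\beta})\,dv\Big)dB(y),\qquad I_3=\int[Ar^p-\omega r^m]_+\,dy .$$

*Estimate of I₁.* By Lemma 1, X ≤ z, so Uρ′ is nondecreasing and ρ′ ≤ Λ/U. Since F′/F ≤ α, the expression being squared in I₁ lies between 0 and $\Lambda e^x(1-e^{-\alpha\min(\sigma,1-r)})/\alpha$. Integrating by parts,
$$I_1\le\frac{\Lambda^2}{n\alpha^2}\,\mathcal I(n/\alpha),\qquad \mathcal I(a)=2e^{2x}\int_0^x(1-e^{-v})e^{-(1+a)v}dv .$$
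We have $\sinh^2x=e^{2x}\int_0^x(1-e^{-2v})e^{-2v}dv$. Comparing integrands gives $\mathcal I(3/2)\le\sinh^2x$. Also $\mathcal I(0)=(e^x-1)^2\le4\sinh^2x$. For 0 < a ≤ 3/2, Hölder's inequality gives
$$\mathcal I(a)\le4^{1-2a/3}\sinh^2x\le(1.6/a)\sinh^2x.$$
Therefore
$$I_1\le\Lambda G_1\frac{\sinh^2x}{\alpha^2},\qquad G_1=\frac\Lambda n\max\Big\{1,\frac{1.6\alpha}n\Big\}.$$

*Estimate of I₂ + I₃.* The inner integral in I₂ is at most βσ²yⁿ⁻². For I₃, put $v=(r/y)^\varepsilon$ and use
$$1-(1+\eta)v\le\frac{(1-v)^2}{4\eta v},\qquad 1-v\le\frac{\varepsilon\sigma v}r.$$
These bound the integrand by $\ell y^{m-2}\varepsilon^2\sigma^2/(4\eta)$. By (22) and (23), I₂ + I₃ ≤ ΛG₂σ², where
$$G_2=\Big(\beta+\frac1{2n}+\frac b{4n}\Big)\Big(\frac b{b+\log n}\Big)^{n-2}\frac b{b+n-2}.$$

We claim that G₂ ≤ b/(3m). The binomial theorem gives
$$(b+n-2)\Big(1+\frac{\log n}b\Big)^{n-2}\ge b+(n-2)(1+\log n)+\frac{C_n}b,\qquad C_n=(n-2)^2\log n+\binom{n-2}2\log^2n.$$
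So it suffices that
$$3m\Big(\beta+\frac1{2n}\Big)\le(n-2)(1+\log n)+2\sqrt{\Big(1-\frac{3m}{4n}\Big)C_n}.$$
For n = 4, the left side is 8.325 and the right side exceeds 8.38. For n ≥ 5, the left side is below 3m and the right side exceeds 4(n−2) ≥ 3m.

*Conclusion.* By (21) and sinh x ≥ x, we have D_σ(R_σ) > 0 once G₀ > G₁ + G₂.

Let n = 4. Then G₁ ≤ α/6 and G₂ ≤ (2α − 1.38)/9, so G₁ + G₂ < 7α/18 − 0.15. With v = 3 + 4α ≥ 9,
$$G_0-\frac{7\alpha}{18}=\frac{2v-42+135/v-81/v^2}{72}\ge-\frac{10}{72}>-0.15 .$$

Let n ≥ 5. Note that G₀ ≥ 4α²/(3m+8α). We show first that $G_1\le\frac9{16}G_0$.

* If α ≤ 5n/8, use that G₀/α increases in α while the first bound for Λ/α decreases. It is enough to check α = 3/2, where the inequality reads 8(n+2)(n+5) ≤ 9n(n+8).
* If α ≥ 5n/8, then G₁ ≤ 0.15α and G₀ ≥ 5α/16.

Finally, $G_2<\frac7{16}G_0$ follows from
$$(2\alpha-1.6)(3m+8\alpha)<\tfrac{21}4m\alpha^2.$$
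At m = 4 this says 5α² − 11.2α + 19.2 > 0, which is true, and the difference of the two sides increases with m. ∎

### 7.2 Dimension 3

Here and in Section 8 it suffices to treat σ ≤ 1. Indeed, for σ ≥ 1 and fixed R < 1,
$$D_\sigma(R)=Ce^{2\alpha\sigma}+\Lambda R^n/n-M_*,$$
with C independent of σ. If this is positive at σ = 1, then C > 0 and it stays positive.

Now U is proportional to sinh(ks)/s. Thus α = k coth k − 1 and Λ = 1 − k²/sinh²k. The condition Λ > 3L₀ reads sinh²k > k² + k⁴. Since (sinh²k − k²)/k⁴ is increasing, this forces k > 2.7 and α > 1.7.

Let r = (y−σ)₊ and C = (α − 3/2)/4. We claim that
$$[\omega r^2-Ar^{3/2}]_+\le\omega(y-\sigma)^2-\ell\big(y^2-\tfrac32y\sigma\big)+C\ell\sigma^2 .$$
This is clear where ℓ = 0. Elsewhere, the right side equals
$$\ell\big[\eta(y-\sigma)^2-\tfrac12\sigma(y-\sigma)+(\tfrac12+C)\sigma^2\big],$$
which is nonnegative because (22) and (23) give η(1/2 + C) ≥ 1/16. It also dominates $\omega r^2-Ar^{3/2}$, by convexity of $r^{3/2}$. This proves the claim.

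Insert the claim in (12) at s = 1. The terms of order 0 and 1 in σ cancel, by (14). By (1), $\alpha-\int_0^1\omega=\int_0^1(B-L)-\Lambda$. Also ∫ℓ ≤ 2Λ/3. Hence
$$D_\sigma(1-\sigma)\ge-\Lambda\sigma^2\Big(\frac\alpha6+\frac34-I\Big),\qquad I=\frac1\Lambda\int_0^1(B-L).$$

Since Λ ≤ 1, we have $D_\sigma'\ge\Lambda\Gamma_{2\alpha}$. Direct integration gives
$$\int_{1-\sigma}^1\Gamma_{2\alpha}=-\int_0^\sigma w^2\big(e^{2\alpha(\sigma-w)}-1\big)dw=-\frac1{4\alpha^3}\sum_{i\ge4}\frac{(2x)^i}{i!}\ge-\frac{\sinh^2x-x^2}{\alpha^3}.$$
The last step uses $\sum_{i\ge4}(-2x)^i/i!\ge0$.

For κ = 2α, the proof of (21) works with M = 4α, and we define R_σ with this M. It gives G₀ = α/2 − 1/12 ≥ 1/α. Adding the three estimates,
$$D_\sigma(R_\sigma)\ge\Lambda\sigma^2\Big(\frac\alpha3+I-\frac56\Big).$$

It remains to bound I. Let 3L(s̃) = Λ, so that s̃ ≤ 1 − (log 3)/(2α). By (8), the bound L′ ≤ 2αL and the convexity of L,
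$$I\ge\frac{1-e^{-2\alpha\tilde s}}{3\alpha}+\frac{1-\tilde s}3\ge\min\Big\{\frac13,\frac{1.44}{3\alpha}\Big\}.$$
The second inequality follows from concavity in s̃. Since α > 1.7, we get α/3 + I > 5/6. ∎

## 8. Proposition 2 for n = 2 and α ≥ 4.1

By Lemma 1, 0.445 < α/(1+2α) ≤ Λ ≤ 0.8, and ρ(s) ≥ α + 0.8 − 0.8/s. Hence
$$U(s)^2\le e^{-2(\alpha+0.8)\tau}s^{-1.6},\qquad \Pi(s)=\frac{U^2(Y+z)}{s^2}\le e^{-2(\alpha+0.8)\tau}s^{-3.6}(0.8+\alpha s).$$
At s = 1/3 and s = 2/3, the last bound decreases in α. Evaluating it at α = 4.1 gives 2L₀ ≤ Π(1/3) < 0.17 and Π(2/3) < 0.59. Thus 2L₀ < Λ. Moreover, 0.6·0.59 + 0.4·0.17 < Λ, so $s_*>2/3$.

The range $s\le s_*$ was treated in Section 5.

### 8.1 The range s\* ≤ s < 1

In (13), use K ≤ 1/3 and Lτμ = U²(α − ρ) ≥ U²Λτ. This gives
$$\frac D\Lambda\ge ts\Big(1-\frac L\Lambda\Big)-\frac{t^2}6-\frac{\tau^2}2-s\tau(1-U^2).$$
Choose t = 3s(1 − L/Λ), which tends to 0 as s → 1.

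On [2/3,1] we have z > 2.4, so J ≥ 1.25z − 1 ≥ 0.8z. Hence
$$1-L/\Lambda\ge Z:=1-U^{4/5}.$$
For τ ≤ 1/3, the bound on U gives $Z\ge1-e^{-3.14\tau}\ge1.94\tau$. Also $1-U^2\le Z(\frac52-\frac32Z)$. Therefore
$$\frac D\Lambda\ge sZ\Big(\frac32Z-\frac52\tau\Big)-\frac{\tau^2}2\ge\Big(\frac23\cdot1.94\cdot0.41-\frac12\Big)\tau^2>0 .$$

### 8.2 The range s > 1

We use the notation at the start of Section 7, with σ ≤ 1 and r = (y−σ)₊. Now ω ≥ 10ℓ/9. We claim that
$$[\omega r-Ar^{2/3}]_+\le\omega r-\ell\Big(y-\frac23\sigma-\frac{4\sigma^2}{9y}\Big).$$
For y ≤ σ, the left side vanishes and the right side is nonnegative. For y ≥ σ, the right side is at least ℓ(y − 2σ)²/(9y) ≥ 0. It also dominates $\omega r-Ar^{2/3}$, because $(1-v)^{2/3}\ge1-\frac23v-\frac13v^2$ on [0,1]. This proves the claim.

Insert it in (12) at s = 1, and write r = (y−σ) + (σ−y)₊. By (14) and ∫ℓ/y ≤ 3Λ/2,
$$D_\sigma(1-\sigma)\ge-\tfrac23\Lambda\sigma^2-\int_0^\sigma\omega(y)(\sigma-y)\,dy\ge-\tfrac23\Lambda\sigma^2-\Lambda\sigma^4 .$$
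The last step uses ω ≤ q − q(0), the power series of q, and the identity $\int_0^1q(y)(1-y)\,dy=\Lambda$, which follows from (1).

Take R = 1 − 2σ/3. For 2σ/3 ≤ w ≤ σ, put v = 2α(σ − w), so that v ≤ αw. Since Λ ≤ 1,
$$\Lambda\Gamma_{\alpha/\Lambda}(1-w)\ge\alpha we^v-(e^v-1)\ge(\alpha w-v)+v(\alpha w-v/2).$$
Integrating in w gives
$$D_\sigma(R)\ge\Big(\frac\alpha6-\frac23\Lambda\Big)\sigma^2+\Big(\frac{5\alpha^2}{81}-\Lambda\Big)\sigma^3>0 .$$
This completes the proof of Proposition 2 and of the theorem. ∎
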